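\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\pa{\partial}
\def\pth{\partial_\theta}
\def\Bb{\overline B}
\def\cL{{\mathcal L}}
\def\sD{{\mathsf D}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Dom}{Dom}
\numberwithin{equation}{section}

\begin{document}

\title{Slowly deformed ideal fluids: an adiabatic theorem for the
two-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent
{\bf Abstract.}
We consider the two-dimensional Euler equations in a container whose shape
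changes on the slow time scale $1/\eps$. Vanneste and Wirosoetisno predicted,
by formal expansions, that a stable steady flow then follows the steady flows
with the same vorticity distribution, and that the particles pick up a
geometric angle. We prove the first prediction under their assumptions,
allowing arbitrary bounded perturbations of the initial vorticity. When the
wall starts from rest, we prove both predictions under a weaker stability
assumption. In that case the steady flows are followed up to times $\eps^{-M}$,
for every $M$, and a cyclic deformation restores the flow up to $O(\eps^M)$.
The assumptions are checked for small deformations of any smooth positive
monotone circular vortex, and for large deformations of convex containers with
nearly uniform vorticity.

\tableofcontents

\section{Introduction}

A conservative system which starts at a stable equilibrium is expected to
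follow this equilibrium when its parameters vary slowly. This adiabatic
principle is well understood for linear Schr\"odinger equations
\cite{Kato50,Nenciu93} and in classical mechanics \cite{Neishtadt84}, where it
comes with the geometric angle of Hannay \cite{Hannay85}. Nonlinear versions
have been obtained for equations of Schr\"odinger type \cite{GG17,FJ20,BS26}.

For an ideal incompressible fluid in the plane, the natural parameter is the
shape of the container, and stable equilibria are provided by Arnold's theorems
\cite{Arnold66}. Wirosoetisno and Vanneste \cite{WV05} showed that suitable
steady flows persist, with the same vorticity distribution, under small
deformations of the domain. The local structure of the set of steady flows was
further described by Choffrut and \v{S}ver\'ak \cite{CS12}, and by Constantin,
Drivas and Ginsberg \cite{CDG21}. These results concern the stationary
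equations. The evolution problem in a moving domain is globally solvable
\cite{Kozono85,FL07}, but the existence theory does not say which flow is
observed after a long time.

In \cite{VW08}, Vanneste and Wirosoetisno consider an Arnold stable flow with
nested closed streamlines, in a domain which moves at speed $\eps$. Expanding in
powers of $\eps$, they find that for times of order $1/\eps$ the flow depends at
leading order only on the current shape, and they compute a geometric angle for
the particles. Their derivation is formal, and they leave the proof of adiabatic
invariance for future work. To our knowledge, no proof has appeared.

We give one here, and we go beyond the time scale of the formal theory: if the
wall starts from rest, the steady flows are followed for times longer than any
power of $1/\eps$. Thus slow cycling of the container produces no hysteresis at
any order in $\eps$, even after $\eps^{-M}$ cycles. Energy estimates alone do
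not give this, because the wall does work on the fluid and they lose a constant
factor at each cycle. We use instead the total action of the vorticity waves,
which we show to be conserved to all orders by the linearized equation.
Throughout, the steady flows are smooth, with monotone vorticity and a single
cell; separatrices and vortex patches are not treated.

\section{Statement of the results}
\label{sec:result}

Let $B\subset\R^2\simeq\mathbb C$ be the unit disc and let $\Lambda\subset\R^d$
be open. A \emph{smooth family of domains} is a family
$D_\lambda=h_\lambda(B)$, $\lambda\in\Lambda$, where the embeddings
$h_\lambda:\Bb\to\R^2$ are smooth in $(\lambda,y)$. All domains have area $\pi$.
A \emph{path} is a smooth map $\gamma$ from $[0,\infty)$ to a compact subset of
$\Lambda$, each derivative of which is bounded. It is \emph{at rest} at $s$ if
$\gamma^{(j)}(s)=0$ for all $j\ge1$. We study the problem
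\begin{equation}\label{eq:euler}
\left\{
\begin{array}{ll}
\pa_t\omega^\eps+u^\eps\cdot\nabla\omega^\eps=0,\quad
\dv u^\eps=0,\quad \curl u^\eps=\omega^\eps
& \text{in } D_{\gamma(\eps t)},\\
u^\eps\cdot n=V^\eps & \text{on } \pa D_{\gamma(\eps t)},\\
\omega^\eps_{|t=0}=\omega_{\rm in},
\end{array}
\right.
\end{equation}
where $V^\eps$ is the normal velocity of the wall. Smooth data give a unique
global classical solution \cite{Kozono85}, which is smooth by the usual Schauder
bootstrap. Bounded data give global weak solutions with bounded vorticity
\cite{FL07}.

We write $\nabla^\perp=(\pa_2,-\pa_1)$, so that $\curl\nabla^\perp=-\Delta$.
Smooth radial functions on $\Bb$ are viewed as smooth functions of
$I=|y|^2/2\in[0,1/2]$, and a prime on such a function means ${\rm d}/{\rm d}I$.
The average over circles centered at $0$ is denoted by $\Pi$. The scalar product
and the norm of $L^2(B)$ are $(\cdot\mid\cdot)$ and $\|\cdot\|$. For a smooth
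embedding $g:\Bb\to\R^2$ we set $\Delta_g\phi=(\Delta(\phi\circ g^{-1}))\circ g$,
and we call $g$ a \emph{chart} if $\det Dg=1$.

\begin{definition}\label{def:eddy}
An \emph{eddy} consists of a chart $g$ and of smooth radial functions $\Psi$ and
$\Omega$ such that
$$
-\Delta_g\Psi=\Omega,\qquad \Psi_{|\pa B}=0,\qquad
\varpi:=-\Psi'>0\ \text{ on }\Bb .
$$
A \emph{family of eddies} $(g_\lambda,\Psi_\lambda,\Omega)_{\lambda\in\Lambda}$
is required to be smooth in $(\lambda,y)$, with $g_\lambda(B)=D_\lambda$ and
with $\Omega$ independent of $\lambda$.
\end{definition}

The functions $\psi_\lambda=\Psi_\lambda\circ g_\lambda^{-1}$ and
$\omega_\lambda=\Omega\circ g_\lambda^{-1}$ are the stream function and the
vorticity of a steady flow in $D_\lambda$, whose particles turn with frequency
$\varpi_\lambda$. Conversely, up to its orientation, every smooth steady flow
with a single, nondegenerate stagnation point is of this form
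(Lemma~\ref{lem:charts}). The slope of $\omega_\lambda$ as a function of
$\psi_\lambda$ is $f_\lambda=-\Omega'/\varpi_\lambda$. Set
\begin{equation}\label{eq:defL}
\cL_\lambda=-\Delta_{g_\lambda}-f_\lambda(1-\Pi),
\end{equation}
with the Dirichlet condition; this operator already appears in \cite{VW08}. We
use two stability conditions, each required for all $\lambda$:
\begin{itemize}
\item[(A)] $\Omega'$ does not vanish, and $\max f_\lambda<\mu_1(D_\lambda)$, the
first Dirichlet eigenvalue of $D_\lambda$;
\item[(S)] $\Omega$ is monotone (not necessarily strictly), and
$(\cL_\lambda\phi\mid\phi)>0$ for all nonzero $\phi\in H^1_0(B)$.
\end{itemize}
Condition (A) is the hypothesis of Arnold's two theorems, and is the one made in
\cite{VW08}. It implies (S). Under (S) the operator $\cL_\lambda$ is invertible,
and we define radial functions $\alpha_1,\dots,\alpha_d$ by
\begin{equation}\label{eq:alpha}
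\alpha_j(\lambda,\cdot)=\big(\Pi\cL_\lambda^{-1}\eta_j\big)',\qquad
\eta_j=\big[\curl\big((\pa_{\lambda_j}g_\lambda)\circ g_\lambda^{-1}\big)\big]
\circ g_\lambda .
\end{equation}
Our main result is the following.

\begin{theorem}\label{th:main}
Consider a family of eddies satisfying {\rm(S)}, a path $\gamma$ which is at
rest at $0$, and an integer $M\ge1$. There are $C,\eps_0>0$ with the following
property. Let $\eps\in(0,\eps_0)$, and let $\omega_{\rm in}=\omega_{\gamma(0)}$,
or more generally let $\omega_{\rm in}$ be smooth with
$\|\omega_{\rm in}-\omega_{\gamma(0)}\|_{C^1}\le\eps^{40M}$. Then, for
$0\le t\le\eps^{-M}$ and $s=\eps t$:

\noindent(i) the solution to \eqref{eq:euler} satisfies, in
$\overline{D}_{\gamma(s)}$,
\begin{equation}\label{eq:track}
\|\omega^\eps(t)-\omega_{\gamma(s)}\|_{C^1}
+\|u^\eps(t)-\nabla^\perp\psi_{\gamma(s)}\|_{C^1}\le C\eps ;
\end{equation}
(ii) if $\gamma$ is at rest at $s$, the left-hand side of \eqref{eq:track} is at
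most $C\eps^M$;

\noindent(iii) if $g_{\gamma(s)}(Y(t))$ is the position of the particle issued
from $g_{\gamma(0)}(y)$, $y\in\Bb$, then
$$
\big||Y(t)|-|y|\big|\le C\eps,\qquad
\big|Y(t)-e^{i\vartheta(t)}y\big|\le C\eps(1+s),
$$
where
\begin{equation}\label{eq:angle}
\vartheta(t)=\frac1\eps\int_0^s\varpi_{\gamma(s')}(y)\,{\rm d}s'
+\int_{\gamma_{|[0,s]}}\sum_{j=1}^d\alpha_j(\lambda,y)\,{\rm d}\lambda_j .
\end{equation}
\end{theorem}

The order $\eps$ in \eqref{eq:track} is optimal, since it is the order of
$u^\eps\cdot n$ on a moving wall. The last term in \eqref{eq:angle} does not
depend on the parametrization of the path: it is the geometric angle.

The proof has three steps. We first correct the charts so that, in the corrected
frame, $\Omega$ is a solution up to an error $O(\eps^N)$, with $N$ arbitrary. We
then show that solutions of the linearized equation grow at most by a fixed power
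of the length of the time interval. Here (S) makes the energy of the linear waves
definite and separates their positive frequencies from their negative ones. This
yields an almost conserved action, which controls a negative norm of the
vorticity. Finally, the derivatives of the perturbation grow only polynomially
under differential rotation, and taking $N$ large closes the nonlinear estimates.

Under Arnold's condition and on the time scale $1/\eps$, the wall may start
abruptly and the data need not be smooth or prepared.

\begin{theorem}\label{th:rough}
Consider a family of eddies satisfying {\rm(A)}, any path $\gamma$, and $s_0>0$.
There are $C,\eps_0>0$ such that, for $\eps\in(0,\eps_0)$, every weak solution to
\eqref{eq:euler} with bounded vorticity satisfies
$$
\sup_{0\le t\le s_0/\eps}\|\omega^\eps(t)-\omega_{\gamma(\eps t)}\|_{L^2}
\le C\big(\|\omega_{\rm in}-\omega_{\gamma(0)}\|_{L^2}+\eps\big).
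$$
\end{theorem}

Neither theorem restricts the size of the deformation, but both assume, as does
\cite{VW08}, that the stable steady flows exist along the path. The next
proposition provides them in two situations. Its first part is a variant of the
persistence results of \cite{WV05,CDG21}, which we need under condition (S) and
with smooth dependence on $\lambda$.

\begin{proposition}\label{prop:exist}
Let $(D_\lambda)_{\lambda\in\Lambda}$ be a smooth family of domains.

\noindent(a) The flow of an eddy in $D_{\lambda_*}$ which satisfies {\rm(S)}
belongs to a family of eddies satisfying {\rm(S)}, defined in a neighbourhood of
$\lambda_*$.

\noindent(b) Assume that each $\pa D_\lambda$ has positive curvature. Let
$\Lambda'\Subset\Lambda$ be open and convex, and let $\Omega_1$ be smooth and
monotone. For $|\kappa|$ small, there is a family of eddies over the whole of
$\Lambda'$, with $\Omega=1+\kappa\Omega_1$, which satisfies {\rm(S)}.
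\end{proposition}

In the disc, (S) holds however steep the monotone profile is
(Lemma~\ref{lem:circular}). This gives a statement with no stability assumption
left to check. It covers, for instance, Gaussian and compactly supported
vortices.

\begin{corollary}\label{cor:disc}
Let $\Omega\ge0$ be smooth, radial and monotone, with $\Omega(0)>0$, and let
$(D_\lambda)$ be a smooth family of domains with $D_0=B$. There is a
neighbourhood $\Lambda_0$ of $0$ with the following property. For every
$1$-periodic path in $\Lambda_0$ which is at rest at $0$, with $\gamma(0)=0$, and
for every $M\ge1$, there are $C,\eps_0>0$ such that the solution to
\eqref{eq:euler} with $\omega_{\rm in}=\Omega$ and $\eps<\eps_0$ satisfies
$$
\|\omega^\eps(j/\eps)-\Omega\|_{C^1(\Bb)}\le C\eps^M
\quad\text{for all integers } 0\le j\le\eps^{-M}.
$$
\end{corollary}

\section{Preliminaries}

\subsection{Calculus in the disc}

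Let $\pth=y_1\pa_2-y_2\pa_1$. The bracket
$\{\phi,\chi\}=\nabla^\perp\phi\cdot\nabla\chi$ is preserved by charts, and
\begin{equation}\label{eq:bracket}
\{\phi,F\}=F'\,\pth\phi\qquad\text{when $F$ is radial.}
\end{equation}
The operator
$$
\pth^{-1}\phi(y)=\frac1{2\pi}\int_0^{2\pi}(\tau-\pi)\,\phi(e^{i\tau}y)\,{\rm d}\tau
$$
satisfies $\pth\pth^{-1}=1-\Pi$. Both $\Pi$ and $\pth^{-1}$ are superpositions of
rotations. Hence they are bounded on all Sobolev and H\"older spaces, commute with
multiplication by radial functions, and preserve the Dirichlet condition.

If $g$ is a chart, then $\Delta_g=\dv\big((Dg^TDg)^{-1}\nabla\,\cdot\big)$. The
Dirichlet inverse $G_g=(-\Delta_g)^{-1}$ is self-adjoint and positive on $L^2(B)$,
with norm $1/\mu_1(g(B))$. We write
$\mathcal E_\lambda(\phi)=(-\Delta_{g_\lambda}\phi\mid\phi)$ for
$\phi\in H^1_0(B)$.

\begin{lemma}\label{lem:L}
Assume {\rm(S)}. For each compact subset of $\Lambda$ there is $q\in(0,1)$ such
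that, for $\lambda$ in this set and $\phi\in H^1_0(B)$,
\begin{equation}\label{eq:q}
\int_B f_\lambda\,|(1-\Pi)\phi|^2\le q\,\mathcal E_\lambda(\phi).
\end{equation}
For every integer $l\ge0$, $\cL_\lambda$ is an isomorphism from
$H^{l+2}\cap H^1_0$ onto $H^l$, and its inverse is smooth in $\lambda$.
\end{lemma}

\begin{proof}
The left-hand side of \eqref{eq:q} is weakly continuous on $H^1_0$. Its supremum
over $\{\mathcal E_\lambda\le1\}$ is therefore attained, and is less than $1$ by
(S). This supremum is continuous in $\lambda$, which gives \eqref{eq:q}. Thus
$\cL_\lambda$ is coercive. The rest follows from the Lax--Milgram lemma and
elliptic regularity, because $f_\lambda(1-\Pi)$ is bounded on each $H^l$.
\end{proof}

\subsection{About steady flows}
\label{sec:steady}

\paragraph{Straightening the streamlines.}
Call a smooth function on $\overline D_\lambda$ \emph{single-cell} if it vanishes
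on the boundary and if its only critical point in $\overline D_\lambda$ is a
nondegenerate interior maximum. Let $\psi_*$ be single-cell on
$\overline D_{\lambda_*}$. By the Morse lemma, continued up to the boundary along
a gradient-like flow, we may choose the embeddings $h_\lambda$ orientation
preserving and such that
$$
\psi_*\circ h_{\lambda_*}=\psi^0:=(\max\psi_*)(1-|y|^2).
$$
Let $E$ be the space of smooth functions on $\Bb$ which vanish on $\pa B$, and let
$U$ be a small $C^6$ neighbourhood of $\psi^0$ in $E$. Each $\psi\in U$ has a
unique critical point $y_\psi$, close to $0$. Put $m=\psi(y_\psi)$ and
$\iota(y)=y+\beta(y)y_\psi$, where $\beta\in C_c^\infty(B)$ is fixed and
$\beta(0)=1$. Define $\Xi$ by
\begin{equation}\label{eq:Xi}
\Xi(\iota(y))=Q(y)^{1/2}y,\qquad
Q(y)=-\frac1m\int_0^1(1-\tau)\,D^2(\psi\circ\iota)(\tau y)\,{\rm d}\tau .
\end{equation}
Taylor's formula gives $\psi=m(1-|\Xi|^2)$. The map $\Xi$ is $C^1$ close to the
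identity and sends $\pa B$ into $\pa B$, so it is a diffeomorphism of $\Bb$. Let
$J$ be the density of the image by $\Xi$ of the area measure
$\det Dh_\lambda\,{\rm d}y$. The area enclosed by the level curve of $\psi$ through
a given point is $2\pi\mathcal I_{\lambda,\psi}$, where
\begin{equation}\label{eq:action}
\mathcal I_{\lambda,\psi}=(|y|^2\ell)\circ\Xi,\qquad
\ell(y)=\int_0^1(\Pi J)(\tau y)\,\tau\,{\rm d}\tau .
\end{equation}
These formulas lead to the following global form of the isochoric Morse lemma
\cite{CV79}, proved in Section~\ref{sec:proofcharts}.

\begin{lemma}\label{lem:charts}
Let $\Lambda$ be convex, and let $\psi_\lambda$ be a smooth family of single-cell
functions on a smooth family of domains. There is a smooth family of charts
$g_\lambda:\Bb\to\overline D_\lambda$ such that $\psi_\lambda\circ g_\lambda$ is
radial and $(\psi_\lambda\circ g_\lambda)'<0$.
\end{lemma}

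\paragraph{Energy extrema.}
Under (A), $\omega_\lambda$ is the unique minimizer (if $\Omega'>0$) or the unique
maximizer (if $\Omega'<0$) of the kinetic energy among its rearrangements in
$D_\lambda$. This is Arnold's observation, and it is the case $\eps=0$ of
\eqref{eq:coercive} below. The flow which is followed in our theorems is then
determined by the current shape and by the initial distribution of vorticity.

\paragraph{Circular vortices.}
For $g={\rm id}$ one has $\varpi(I)=\frac1{2I}\int_0^I\Omega$. In
Section~\ref{sec:proofcircular} we check:

\begin{lemma}\label{lem:circular}
An eddy with $g={\rm id}$ and $\Omega$ monotone satisfies {\rm(S)}.
\end{lemma}

\section{Proof of Theorem~\ref{th:main}}

For functions of $(s,y)\in[0,\infty)\times\Bb$, the notation $O(\eps^n)$ means that
each derivative in $(s,y)$ is bounded by a constant times $\eps^n$. Constants never
depend on $\eps$ or on time, and $\eps$ is taken small enough.

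\subsection{First step: corrected charts}

Let $k=k_s:\Bb\to\overline D_{\gamma(s)}$ be charts, and let $\Psi=\Psi_s$ be
radial functions vanishing on $\pa B$. The vector field
\begin{equation}\label{eq:v}
v=\eps\,(\pa_sk)\circ k^{-1}+\nabla^\perp(\Psi\circ k^{-1}),\qquad s=\eps t,
\end{equation}
is divergence free, satisfies the boundary condition in \eqref{eq:euler}, and
transports $\Omega\circ k^{-1}$. It fails to be a solution only through the defect
\begin{equation}\label{eq:defect}
\rho:=\Omega-(\curl v)\circ k
=\Omega+\Delta_k\Psi-\eps\big[\curl\big((\pa_sk)\circ k^{-1}\big)\big]\circ k .
\end{equation}

\begin{lemma}\label{lem:frame}
Assume {\rm(S)}, let $\gamma$ be any path, and let $N\ge2$. One can choose $k$ and
$\Psi$, depending on $\eps$, so that
\begin{equation}\label{eq:frame}
\begin{gathered}
\rho=O(\eps^N),\qquad g_{\gamma(s)}^{-1}\circ k_s={\rm id}+O(\eps),\\
-\Psi_s'=\varpi_{\gamma(s)}
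+\eps\sum_j\alpha_j(\gamma(s),\cdot)\,\dot\gamma_j(s)+O(\eps^2).
\end{gathered}
\end{equation}
Moreover, $k_s=g_{\gamma(s)}$, $\pa_sk_s=0$ and $\Psi_s=\Psi_{\gamma(s)}$ whenever
$\gamma$ is at rest at $s$.
\end{lemma}

\begin{proof}
Call a function \emph{local} if it is a smooth function of
$(\eps,\gamma(s),\dots,\gamma^{(l)}(s),y)$ for some $l$, given by a formula which
does not depend on the path. Local functions are $O(1)$. We construct local $k^n$
and $\Psi^n$ whose defect is $\rho^n=\eps^nr^n$, with $r^n$ local. For $n=1$, take
$k^1=g_\gamma$ and $\Psi^1=\Psi_\gamma$; then $r^1=-\sum_j\dot\gamma_j\eta_j$.

Given $k^n$ and $\Psi^n$, set
$$
\phi=\cL_\gamma^{-1}\big(r^n_{|\eps=0}\big),\qquad
\chi=\varpi_\gamma^{-1}\,\pth^{-1}\phi .
$$
These functions are local by Lemma~\ref{lem:L}, and they vanish on $\pa B$. For
fixed $s$, let $\Theta$ be the flow of $\nabla^\perp\chi$ at time $\eps^n$. It is an
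area preserving diffeomorphism of $\Bb$. Put
$$
k^{n+1}=k^n\circ\Theta,\qquad \Psi^{n+1}=\Psi^n+\eps^n\Pi\phi .
$$
By \eqref{eq:bracket}, $\{\chi,\Psi_\gamma\}=-(1-\Pi)\phi$ and
$\{\chi,\Omega\}=-f_\gamma(1-\Pi)\phi$. Since $\Psi^n=\Psi_\gamma+O(\eps)$, the first
identity gives
$$
\Psi^{n+1}\circ\Theta^{-1}=\Psi^n+\eps^n\phi+O(\eps^{n+1}).
$$
Since $k^n=g_\gamma+O(\eps)$ and $\Delta_{k^n}\Psi^n=-\Omega+O(\eps)$, the second one
gives
\begin{align*}
\Delta_{k^{n+1}}\Psi^{n+1}
&=\big[\Delta_{k^n}(\Psi^{n+1}\circ\Theta^{-1})\big]\circ\Theta\\
&=\Delta_{k^n}\Psi^n+\eps^n\big(\Delta_{g_\gamma}\phi-\{\chi,\Omega\}\big)
+O(\eps^{n+1})\\
&=\Delta_{k^n}\Psi^n-\eps^n\cL_\gamma\phi+O(\eps^{n+1}).
\end{align*}
The last term of \eqref{eq:defect} changes by $O(\eps^{n+1})$. Hence the local
function $\rho^{n+1}$ vanishes to order $n+1$ at $\eps=0$, which completes the
induction.

Take $k=k^N$ and $\Psi=\Psi^N$. The first correction to $\Psi_\gamma$ is
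$-\eps\sum_j\dot\gamma_j\Pi\cL_\gamma^{-1}\eta_j$, so \eqref{eq:frame} holds. For a
constant path, all the corrections vanish. Since $k$, $\pa_sk$ and $\Psi$ are local,
the last assertion follows.
\end{proof}

From now on $k$, $\Psi$, $v$ and $\rho$ are given by Lemma~\ref{lem:frame}, and
$$
\varpi=-\Psi',\qquad G=G_k ,
$$
all evaluated at $s=\eps t$. Define $w$ by $\omega^\eps\circ k=\Omega+w$. The field
$u^\eps-v$ is divergence free and tangent to the boundary of a simply connected
domain, and its curl is $(w+\rho)\circ k^{-1}$. Therefore
\begin{equation}\label{eq:zeta}
u^\eps=v+\nabla^\perp(\zeta\circ k^{-1}),\qquad \zeta=G(w+\rho).
\end{equation}
In the chart $k$, the particles move with velocity $\nabla^\perp(\Psi+\zeta)$, and
\eqref{eq:euler} becomes
\begin{equation}\label{eq:transport}
\pa_tw+\{\Psi+\zeta,\Omega+w\}=0\qquad\text{in }B .
\end{equation}
By \eqref{eq:bracket}, this reads
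\begin{equation}\label{eq:lin}
\pa_tw+\varpi\,\pth w+\Omega'\,\pth Gw=F,
\end{equation}
with
\begin{equation}\label{eq:source}
F=-\Omega'\,\pth G\rho-\{\zeta,w\}.
\end{equation}

\subsection{Second step: the linearized equation}

Let $X$ be the complex Hilbert space $\{z\in L^2(B)\mid\Pi z=0\}$. The operator
$\sD=-i\pth$ is self-adjoint on $X$, and $\|\sD^{-1}\|\le1$. The next lemma
provides the action of the linear waves. Its proof is given in
Section~\ref{sec:proofaction}.

\begin{lemma}\label{lem:action}
Let $\varpi_s$ be real radial functions and $K_s$ bounded operators on $X$,
depending on $s\ge0$ and on $\eps$. Assume that they are smooth in $s$, in the
uniform norm and the operator norm respectively, and that they and each of their
$s$-derivatives are bounded uniformly in $(s,\eps)$. Assume that
$H_s=\varpi_s+\sD^{-1}K_s$ is self-adjoint, and that $\varpi_s\ge c$ and $H_s\ge c$
for a constant $c>0$.

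Then, for each $n\ge1$ and for $\eps$ small, there are bounded self-adjoint operators
$\mathcal A_s$ on $X$ such that
\begin{equation}\label{eq:Alower}
\|\sD^{-1}z\|^2\le C(\mathcal A_sz\mid z)\qquad\text{for all } z\in X,
\end{equation}
and such that every solution $z\in C^1_t(X)\cap C_t(\Dom\sD)$ of
$\pa_tz+i\sD H_{\eps t}z=\varphi$ satisfies
\begin{equation}\label{eq:Aderiv}
\Big|\frac{\rm d}{{\rm d}t}(\mathcal A_{\eps t}z\mid z)\Big|
\le C\big(\eps^n\|z\|^2+\|\varphi\|\,\|z\|\big).
\end{equation}
\end{lemma}

\begin{proposition}\label{prop:lin}
Let $T=\eps^{-M}$ and $T_1\le T$. For $\eps$ small, any smooth functions $w$ and $F$
related by \eqref{eq:lin} on $[0,T_1]$ satisfy
$$
\sup_{[0,T_1]}\|w\|\le CT^3\Big(\|w(0)\|+T\sup_{[0,T_1]}\|F\|\Big).
$$
\end{proposition}

\begin{proof}
\emph{Symmetrization.} As $\Omega$ is monotone, $\Omega'=-\sigma b^2$, where
$\sigma\in\{-1,1\}$ and $b=|\Omega'|^{1/2}$. The function $b$ is radial, bounded and
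independent of time; we never differentiate it or divide by it. Define smooth
functions $p$ and $\tilde z$ by
\begin{align*}
(\pa_t+\varpi\pth)p&=F, & p(0)&=w(0),\\
(\pa_t+\varpi\pth)\tilde z&=\sigma\,\pth Gw, & \tilde z(0)&=0,
\end{align*}
and set $z=b\tilde z$. Then $z\in C^1_t(X)\cap C_t(\Dom\sD)$. Uniqueness for the
transport equation gives $w=p+bz$, so that
\begin{equation}\label{eq:z}
\pa_tz+\varpi\,\pth z=\sigma b\,\pth G(p+bz).
\end{equation}
Equivalently, $\pa_tz+i\sD Hz=\varphi$, with
$$
H=\varpi-\sigma(1-\Pi)\,bGb,\qquad \varphi=\sigma b\,\pth Gp .
$$
The operator $H$ is self-adjoint on $X$, and $H=\varpi+\sD^{-1}K$ with
$K=i\sigma b\,\pth Gb$. By elliptic regularity, $K$ and its $s$-derivatives are
uniformly bounded.

\emph{Positivity of $H$.} Since $H$ differs from its value at $\eps=0$ by $O(\eps)$ in
operator norm, it is enough to treat $\eps=0$, with $\lambda=\gamma(s)$. If $\sigma=-1$,
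then $H\ge\min\varpi_\lambda$. If $\sigma=1$, then $f_\lambda=b^2/\varpi_\lambda$. For
$\xi\in X$ and $\phi=G(b\xi)$, inequality \eqref{eq:q} gives
$$
\mathcal E_\lambda(\phi)=\big(b\xi\mid(1-\Pi)\phi\big)
\le(\varpi_\lambda\xi\mid\xi)^{1/2}\big(q\,\mathcal E_\lambda(\phi)\big)^{1/2}.
$$
Thus $(bGb\,\xi\mid\xi)=\mathcal E_\lambda(\phi)\le q(\varpi_\lambda\xi\mid\xi)$, and
$H\ge(1-q)\min\varpi_\lambda$. Lemma~\ref{lem:action} therefore applies.

\emph{Estimates.} Let $P$, $Z$ and $Z_1$ be the suprema over $[0,T_1]$ of $\|p\|$, $\|z\|$
and $\|\sD^{-1}z\|$. Since $\varpi\pth$ is skew-adjoint,
$P\le\|w(0)\|+T\sup\|F\|$. Next, $bz=\pth(b\,\pth^{-1}z)$, and $\pth$ is a smooth
divergence free vector field, so
$$
\|\pth G(bz)\|\le C\|bz\|_{H^{-1}}\le C\|\sD^{-1}z\| .
$$
Hence \eqref{eq:z} yields $Z\le CT(P+Z_1)$. On the other hand, $z(0)=0$ and
$\|\varphi\|\le CP$, so Lemma~\ref{lem:action} with $n=3M+1$ yields
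$Z_1^2\le CT(\eps^nZ^2+PZ)$. As $T^3\eps^n=\eps$, we obtain
$$
Z^2\le C\big(T^2P^2+\eps Z^2+T^3PZ\big).
$$
For $\eps$ small this gives $Z\le CT^3P$, and the result follows from $w=p+bz$.
\end{proof}

\subsection{Third step: the nonlinear estimates}

Take $N=40M$ and $T=\eps^{-M}$. The path is at rest at $0$, so $k_0=g_{\gamma(0)}$ and
$\|w(0)\|_{C^1}\le C\eps^N$. Let $T_1$ be the largest time in $(0,T]$ such that
\begin{equation}\label{eq:boot}
\|w(t)\|_{C^1}\le\eps^{5M}\qquad\text{for } t\in[0,T_1].
\end{equation}
All the estimates below are on $[0,T_1]$.

\subsubsection{\texorpdfstring{$L^2$}{L2} estimate}

By \eqref{eq:zeta}, \eqref{eq:source} and \eqref{eq:boot},
$\|F\|\le C\eps^N+C\eps^{5M}\|w\|$. Proposition~\ref{prop:lin} gives
$$
\sup\|w\|\le C\eps^{36M}+C\eps^M\sup\|w\|,
$$
so $\|w\|\le C\eps^{36M}$. We combine the interpolation inequality
$\|w\|_{C^{0,1/2}}\le C\|w\|^{1/4}\|w\|_{C^1}^{3/4}$ with the Schauder estimate for $G$,
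and get
\begin{equation}\label{eq:zetaC2}
\|\zeta\|_{C^2}\le C\eps^{9M}.
\end{equation}

\subsubsection{\texorpdfstring{$C^1$}{C1} estimate}

Let $\mathcal T=\pa_t+\varpi\pth+\{\zeta,\cdot\}$ be the derivative along the
trajectories, which remain in $\Bb$. Differentiating \eqref{eq:transport}, and using
$\nabla\pth w=\pth\nabla w+\nabla^\perp w$, we find
\begin{align*}
\mathcal Tw&=-\Omega'\pth\zeta,\\
\mathcal T\pth w&=-\Omega'\pth^2\zeta-\{\pth\zeta,w\},\\
\mathcal T\nabla w&=-\varpi\nabla^\perp w-(\pth w)\nabla\varpi
-\nabla(\Omega'\pth\zeta)-\{\nabla\zeta,w\}.
\end{align*}
By \eqref{eq:boot} and \eqref{eq:zetaC2}, the first two right-hand sides are bounded by
$C\eps^{9M}$. Thus $|w|+|\pth w|\le C\eps^{8M}$. In the third equation,
$\varpi\nabla^\perp w$ is orthogonal to $\nabla w$ and does not change its length, while
the other terms are bounded by $C\eps^{8M}$. Therefore
\begin{equation}\label{eq:wC1}
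\|w\|_{C^1}\le C\eps^{7M}.
\end{equation}
For $\eps$ small this strictly improves \eqref{eq:boot}, so $T_1=T$.

\subsubsection{Conclusion}

We have $\omega^\eps=(\Omega+w)\circ k^{-1}$, and $u^\eps$ is given by \eqref{eq:v} and
\eqref{eq:zeta}. Assertions (i) and (ii) follow from \eqref{eq:zetaC2}, \eqref{eq:wC1} and
Lemma~\ref{lem:frame}.

For (iii), write the position of the particle as $k_s(\tilde Y(t))$. Then
$\tilde Y(0)=y$, $|\tilde Y-Y|\le C\eps$, and
$$
\frac{{\rm d}\tilde Y}{{\rm d}t}
=i\varpi(\tilde Y)\tilde Y+\nabla^\perp\zeta(\tilde Y).
$$
The first term does not change $|\tilde Y|$, so \eqref{eq:zetaC2} gives
$\big||\tilde Y|-|y|\big|\le C\eps^{8M}$. Set
$\tilde\vartheta(t)=\int_0^t\varpi_{\eps t'}(y)\,{\rm d}t'$. Since $\varpi$ is radial, the
time derivative of $e^{-i\tilde\vartheta}\tilde Y$ is bounded by $C\eps^{8M}$, whence
$|\tilde Y-e^{i\tilde\vartheta}y|\le C\eps^{7M}$. Finally
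$|\tilde\vartheta-\vartheta|\le C\eps^2t=C\eps s$, by \eqref{eq:frame}.
Theorem~\ref{th:main} is proved.
\hfill$\square$

\section{Proof of Theorem~\ref{th:rough}}

We use a time dependent version of Arnold's energy--Casimir functional, in the chart of
Lemma~\ref{lem:frame} with $N=2$. Equation \eqref{eq:transport} now holds in the sense of
distributions. Since $k$ preserves area and is $O(\eps)$ close to $g_\gamma$,
\begin{equation}\label{eq:compare}
\Big|\,\|w(t)\|-\|\omega^\eps(t)-\omega_{\gamma(\eps t)}\|_{L^2}\Big|\le C\eps .
\end{equation}

\paragraph{The functional.}
As $\Omega'$ does not vanish, there is $\Phi_s\in C^2(\R)$, smooth in $s$, such that
$\Phi_s'(\Omega)=\Psi_s$ and such that $\Phi_s''$ is constant on each side of the range of
$\Omega$. (Primes on $\Phi_s$ are ordinary derivatives.) The values of $\Phi_s''$ are those
of $\Psi_s'/\Omega'=1/f_{\gamma(s)}+O(\eps)$, and $|\pa_s\Phi_s''|\le C$. Set
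\begin{gather*}
\mathcal B_s=\Phi_s(\Omega+w)-\Phi_s(\Omega)-\Psi_sw
=w^2\int_0^1(1-\tau)\Phi_s''(\Omega+\tau w)\,{\rm d}\tau,\\
\mathcal H(t)=\int_B\mathcal B_{\eps t}-\frac12(Gw\mid w).
\end{gather*}
Recall that $0\le G\le1/\mu_1(D_{\gamma(s)})$. By (A), for $\eps$ small,
\begin{equation}\label{eq:coercive}
C^{-1}\|w\|^2\le\sigma\mathcal H\le C\|w\|^2,\qquad \sigma=-\sign\Omega' ,
\end{equation}
with $C$ independent of the solution.

\paragraph{Its derivative.}
The field $\nabla^\perp(\Psi+\zeta)$ is divergence free, tangent to $\pa B$, and bounded in
$H^1$. By \cite{DL89}, $w$ is continuous in time with values in $L^2$, and the distribution
function of $\Omega+w$ is conserved. So, for fixed $s$, $\int_B\Phi_s(\Omega+w(t))$ does not
depend on $t$. Also, $w$ is Lipschitz in time with values in $H^{-1}$, and
$$
\langle\pa_tw,\phi\rangle=\int_B(\Omega+w)\{\Psi+\zeta,\phi\},\qquad\phi\in H^1_0(B).
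$$
We apply this with $\phi=\Psi+Gw$, for which $\Psi+\zeta=\phi+G\rho$. It follows that
$\mathcal H$ is Lipschitz and that, almost everywhere,
$$
\frac{{\rm d}\mathcal H}{{\rm d}t}
=\eps\int_B\pa_s\mathcal B_s-\frac\eps2\big((\pa_sG)w\mid w\big)
-\int_B(\Omega+w)\{G\rho,\Psi+Gw\},
$$
where $\pa_s\mathcal B_s$ is taken at fixed $w$. The first two terms are bounded by
$C\eps\|w\|^2$. In the last one, the part which does not contain $w$ is
$\int_B\Omega\Psi'\pth G\rho=0$. The rest is bounded by $C\eps^2(\|w\|+\|w\|^2)$, because
$|\nabla G\rho|\le C\eps^2$. With \eqref{eq:coercive}, we get
$$
\frac{\rm d}{{\rm d}t}(\sigma\mathcal H)\le C\eps\,(\sigma\mathcal H+\eps^2).
$$
By Gronwall's lemma, $\|w(t)\|^2\le Ce^{Cs_0}(\|w(0)\|^2+\eps^2)$ for $t\le s_0/\eps$. In view
of \eqref{eq:compare}, this is the claim.
\hfill$\square$

\section{Proof of Proposition~\ref{prop:exist} and Corollary~\ref{cor:disc}}

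\paragraph{Proof of Proposition~\ref{prop:exist} (a).}
We use the notation of Section~\ref{sec:steady}, where $\psi_*$ is the stream function of the
given eddy, and we extend $\Omega$ smoothly to $\R$. By Lemma~\ref{lem:charts}, a family of
eddies is obtained from any smooth family of solutions $\psi\in U$ of
$$
\mathcal P(\lambda,\psi):=-\Delta_{h_\lambda}\psi-\Omega(\mathcal I_{\lambda,\psi})=0 .
$$
We know that $\mathcal P(\lambda_*,\psi^0)=0$. We apply the Nash--Moser theorem in the
following form \cite[Theorems II.3.1.1 and III.1.1.1]{Hamilton82}. If a smooth tame map between
tame Fr\'echet spaces has an invertible derivative at each point of an open set, and if the
family of inverses is continuous and satisfies tame estimates, then the map is locally
invertible there, with a smooth inverse.

By \eqref{eq:Xi} and \eqref{eq:action}, $\mathcal P$ is built from the finite dimensional smooth
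map $\psi\mapsto y_\psi$, differential operators, linear averages, and compositions and
inversions of diffeomorphisms. It is therefore a smooth tame map with values in $C^\infty(\Bb)$
\cite[Section II.2]{Hamilton82}.

Let $\Pi_\psi$ be the time average along the streamlines of $\psi$, and let $2\pi/\varpi_\psi$ be
their period, both for the area measure $\det Dh_\lambda\,{\rm d}y$:
\begin{equation}\label{eq:Pipsi}
\Pi_\psi\phi=\frac{\Pi\big(J\,(\phi\circ\Xi^{-1})\big)}{\Pi J}\circ\Xi,\qquad
\frac1{\varpi_\psi}=\frac{(\Pi J)\circ\Xi}{2m}.
\end{equation}
Since $2\pi\mathcal I_{\lambda,\psi}(y)$ is the area of $\{\psi>\psi(y)\}$, the coarea formula
shows that the derivative of $\mathcal I_{\lambda,\psi}$ in the direction $\phi\in E$ is
$-(\phi-\Pi_\psi\phi)/\varpi_\psi$. This holds on the interior regular levels, hence everywhere
by continuity. Thus
$$
D_\psi\mathcal P=-\Delta_{h_\lambda}-\mathcal K,\qquad
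\mathcal K=-\frac{\Omega'(\mathcal I_{\lambda,\psi})}{\varpi_\psi}\,(1-\Pi_\psi).
$$
At a zero of $\mathcal P$, this is the operator \eqref{eq:defL} in other coordinates. In
particular it is coercive on $H^1_0$ at $(\lambda_*,\psi^0)$. By \eqref{eq:Pipsi}, $\mathcal K$
depends continuously on $(\lambda,\psi)$ in the norm of operators from $H^1$ to $L^2$. So
$D_\psi\mathcal P$ is uniformly coercive in a neighbourhood of $(\lambda_*,\psi^0)$, to which we
restrict ourselves.

Write $|\cdot|_l$ for the norm of $C^{l,1/2}(\Bb)$. The operator $\mathcal K$ is uniformly bounded
on $L^2$ and on $L^\infty$. The estimates for products, compositions and inverses in H\"older
spaces \cite[Appendix A]{Hormander76} give, for $l\ge1$,
$$
|\mathcal K\phi|_l\le C_l\big(|\phi|_l+(1+|\psi|_{l+4})|\phi|_1\big).
$$
For smooth $F$, let $\phi\in H^1_0$ be the solution of $D_\psi\mathcal P\,\phi=F$. The $H^2$
estimate bounds $\phi$ in $L^\infty$, and the $W^{2,p}$ estimates then give
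$|\phi|_1\le C|F|_0$. Schauder theory shows that $\phi\in E$ and that
$|\phi|_{l+2}\le C_l(|F|_l+|\mathcal K\phi|_l)$. Absorbing $|\phi|_l$ by interpolation, we reach
the tame estimate
$$
|\phi|_{l+2}\le C_l\big(|F|_l+(1+|\psi|_{l+4})|F|_0\big).
$$
Continuity of the inverse follows from this estimate and the resolvent identity.

The map $(\lambda,\psi)\mapsto(\lambda,\mathcal P(\lambda,\psi))$ is therefore locally invertible.
This gives a solution which is smooth in $\lambda$ and locally unique. The coercivity of
$D_\psi\mathcal P$ is condition (S).
\hfill$\square$

\paragraph{Proof of Proposition~\ref{prop:exist} (b).}
In a convex planar domain whose boundary has positive curvature, the solution of the Dirichlet
problem $-\Delta\psi=1$ has a unique critical point, which is a nondegenerate maximum
\cite{CC98}. By Hopf's lemma it is single-cell. It defines an eddy with $\Omega=1$, for which (S)
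is obvious. Apply the argument of (a) at each $\lambda_*\in\overline{\Lambda'}$, with parameters
$(\lambda,\kappa)$ near $(\lambda_*,0)$ and with $\Omega=1+\kappa\Omega_1$. Finitely many of the
resulting neighbourhoods, slightly shrunk, cover $\overline{\Lambda'}$. On their overlaps the local
solutions coincide for $\kappa=0$, hence also for small $|\kappa|$, by continuity and local
uniqueness. For such $\kappa$ we obtain a smooth family of single-cell stream functions over
$\Lambda'$, and Lemma~\ref{lem:charts} provides the charts.
\hfill$\square$

\paragraph{Proof of Corollary~\ref{cor:disc}.}
Here $\varpi(I)=\frac1{2I}\int_0^I\Omega$ is positive on $[0,1/2]$, so $\Omega$ defines an eddy with
$g={\rm id}$. By Lemma~\ref{lem:circular} and Proposition~\ref{prop:exist} (a), its flow belongs to a
family satisfying (S) over a neighbourhood $\Lambda_0$ of $0$. At every integer $s$, the path is at
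rest and $\gamma(s)=0$. It remains to apply Theorem~\ref{th:main} (ii), with an integer at least
$M+1$ in place of $M$.
\hfill$\square$

\section{Appendix}

\subsection{The wave action: proof of Lemma~\ref{lem:action}}
\label{sec:proofaction}

Adiabatic invariants of finite dimensional linear Hamiltonian systems are classical (see
\cite{LM75}). Here the frequencies are not isolated, and we only separate them according to their
sign. We adapt to this splitting the superadiabatic iteration of quantum mechanics
\cite{Berry87,JP93,Nenciu93}.

A dot denotes $\pa_s$. For operators, $O(\eps^j)$ means that the operator and each of its
$s$-derivatives have norm at most a constant times $\eps^j$.

\subsubsection{The sign of the generator}

Call a family $L=O(1)$ \emph{admissible} if $H_L=\varpi+\sD^{-1}L$ is self-adjoint and
$H_L\ge c/2$. Both $0$ and $K$ are admissible. Since $\varpi$ commutes with $\sD$, we have
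$H_Lz\in\Dom\sD$ if and only if $z\in\Dom\sD$. The operator
$$
A_L=\sD H_L=\varpi\sD+L,\qquad \Dom A_L=\Dom\sD,
$$
thus has the bounded inverse $H_L^{-1}\sD^{-1}$. For the equivalent scalar product
$(H_L\cdot\mid\cdot)$, this inverse is self-adjoint, with norm at most $2/c$. So $A_L$ is self-adjoint
for that product, and $|A_L|\ge c/2$. Let $S_L=\sign A_L$. Then $S_L^2=1$, and the operators
\begin{equation}\label{eq:selfadj}
H_LS_L\qquad\text{and}\qquad \sD^{-1}S_L=H_L|A_L|^{-1}
\end{equation}
are self-adjoint on $X$. From $|A_L|^{-1}\ge\frac c2A_L^{-2}$ we deduce
\begin{equation}\label{eq:Slower}
(\sD^{-1}S_Lz\mid z)\ge\frac c2\big(H_LA_L^{-1}z\mid A_L^{-1}z\big)
\ge\frac{c}{2\|H_L\|}\,\|\sD^{-1}z\|^2 .
\end{equation}

For $\tau\in\R$, let $R_L=(A_L-i\tau)^{-1}$. The spectral theorem and the identity
$\varpi\sD R_L=1+i\tau R_L-LR_L$ give
$$
(1+|\tau|)\|R_L\|+\|\sD R_L\|\le C .
$$
The same bounds hold for each $s$-derivative of $R_L$, by induction from
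$\dot R_L=-R_L(\dot\varpi\sD+\dot L)R_L$. Now $S_L$ is the strong limit of
$\frac1\pi\int_{-r}^rR_L\,{\rm d}\tau$ as $r\to\infty$. For two admissible families, we get
$$
S_L-S_{\tilde L}=\frac1\pi\int_\R R_L(\tilde L-L)R_{\tilde L}\,{\rm d}\tau ,
$$
where the integral converges in norm, together with all its $s$-derivatives. Consequently
\begin{equation}\label{eq:lipschitz}
L-\tilde L=O(\eps^j)\quad\Longrightarrow\quad S_L-S_{\tilde L}=O(\eps^j).
\end{equation}
For $\tilde L=0$, the operator $S_{\tilde L}=\sign\sD$ does not depend on $s$. Hence $S_L$ is smooth in
$s$, and $S_L=O(1)$.

\subsubsection{Iteration}

Define
$$
W_0=0,\qquad \Sigma_j=S_{K-\eps W_j},\qquad W_{j+1}=\frac i2\,\dot\Sigma_j\Sigma_j .
$$
We check by induction that $W_j=O(1)$ and that $\sD^{-1}W_j$ is self-adjoint. If this holds at rank $j$,
then $K-\eps W_j$ is admissible for $\eps$ small, so $\Sigma=\Sigma_j$ is defined and $W_{j+1}=O(1)$.
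Differentiating $\Sigma^2=1$ and $\Sigma^*\sD^{-1}=\sD^{-1}\Sigma$ gives
$$
\Sigma\dot\Sigma=-\dot\Sigma\Sigma,\qquad \dot\Sigma^*\sD^{-1}=\sD^{-1}\dot\Sigma .
$$
Therefore $(i\sD^{-1}\dot\Sigma\Sigma)^*=-i\sD^{-1}\Sigma\dot\Sigma=i\sD^{-1}\dot\Sigma\Sigma$, which is the
claim at rank $j+1$.

If $W_j-W_{j-1}=O(\eps^{j-1})$, then $\Sigma_j-\Sigma_{j-1}=O(\eps^j)$ by \eqref{eq:lipschitz}. A second
induction thus gives
\begin{equation}\label{eq:W}
W_{j+1}-W_j=O(\eps^j).
\end{equation}

\subsubsection{Almost conservation}

Let $L=K-\eps W_n$, $\Sigma=\Sigma_n=S_L$ and $\mathcal A=\sD^{-1}\Sigma$. Then \eqref{eq:Alower} follows from
\eqref{eq:Slower}. We write the equation for $z$ as
$$
\pa_tz=-iA_Lz-i\eps W_{n+1}z+i\eps(W_{n+1}-W_n)z+\varphi ,
$$
and insert it into
$$
\frac{\rm d}{{\rm d}t}(\mathcal Az\mid z)
=\eps(\sD^{-1}\dot\Sigma z\mid z)+2\,{\rm Re}\,(\mathcal A\,\pa_tz\mid z).
$$
The term $-iA_Lz$ contributes nothing, because $\mathcal AA_Lz=H_L\Sigma z$ and $H_L\Sigma$ is self-adjoint, by
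\eqref{eq:selfadj}. Next,
$$
-i\mathcal AW_{n+1}=\tfrac12\sD^{-1}\Sigma\dot\Sigma\Sigma=-\tfrac12\sD^{-1}\dot\Sigma ,
$$
so the contribution of $-i\eps W_{n+1}z$ cancels $\eps(\sD^{-1}\dot\Sigma z\mid z)$. By \eqref{eq:W}, the two
remaining terms are bounded by $C\eps^{n+1}\|z\|^2+C\|\varphi\|\,\|z\|$. This proves \eqref{eq:Aderiv}.
\hfill$\square$

\subsection{Area preserving charts: proof of Lemma~\ref{lem:charts}}
\label{sec:proofcharts}

We first work near a given $\lambda_*$, and apply \eqref{eq:Xi} and \eqref{eq:action} to
$\psi=\psi_\lambda\circ h_\lambda$. The map $\varrho(y)=\sqrt{2\ell(y)}\,y$ is a radial diffeomorphism of $\Bb$. It
sends $J\,{\rm d}y$ to a measure $\hat J\,{\rm d}y$ which gives each centered disc its Euclidean area, so that
$\Pi\hat J=1$. Following Moser \cite{Moser65}, set, for $\tau\in[0,1]$,
$$
J_\tau=(1-\tau)\hat J+\tau,\qquad
\mathcal V_\tau=\frac{\pth^{-1}\hat J}{J_\tau}\,(-y_2,y_1).
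$$
Then $\pa_\tau J_\tau+\dv(J_\tau\mathcal V_\tau)=0$. Hence the flow $\Theta$ of $\mathcal V_\tau$ at time $1$ preserves
every centered circle and sends $\hat J\,{\rm d}y$ to ${\rm d}y$. The map
$g_\lambda=h_\lambda\circ(\Theta\circ\varrho\circ\Xi)^{-1}$ is a chart, smooth in $\lambda$, and
$\psi_\lambda\circ g_\lambda=m(1-|\varrho^{-1}|^2)$ is radial with negative derivative.

To globalize, note that $I_\lambda=I\circ g_\lambda^{-1}$ does not depend on the local choice of charts: it is the
area enclosed by the streamline, divided by $2\pi$. Each local family of charts gives vector fields
$V_j=(\pa_{\lambda_j}g_\lambda)\circ g_\lambda^{-1}$ with
$$
\dv V_j=0,\qquad (\pa_{\lambda_j}+V_j\cdot\nabla)I_\lambda=0 .
$$
A partition of unity in $\lambda$ produces fields with these two properties over all of $\Lambda$. Their flows
preserve area and $I_\lambda$, and in particular the boundary $\{I_\lambda=1/2\}$. Transporting one chart by these
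fields along the segments issued from a fixed point of $\Lambda$ gives the required family.
\hfill$\square$

\subsection{Circular vortices: proof of Lemma~\ref{lem:circular}}
\label{sec:proofcircular}

The form $(\cL\phi\mid\phi)$ is diagonal with respect to the angular modes $\phi_l(r)e^{il\theta}$. On the mode
$l=0$ it is the Dirichlet integral. For $l\ne0$, consider the speed $a=-\pa_r\Psi=r\varpi$, which is positive on
$(0,1]$. Differentiating $-\Delta\Psi=\Omega$ in $r$ gives
$$
-\pa_r^2a-\frac1r\pa_ra+\frac a{r^2}=fa .
$$
For $\phi_l\in C_c^\infty(0,1)$, we use $l^2\ge1$ and integrate by parts to find
$$
\int_0^1\Big(|\pa_r\phi_l|^2+\Big(\frac{l^2}{r^2}-f\Big)|\phi_l|^2\Big)r\,{\rm d}r
\ge\int_0^1a^2\Big|\pa_r\frac{\phi_l}a\Big|^2r\,{\rm d}r .
$$
By density and Fatou's lemma, this holds whenever $\phi_le^{il\theta}\in H^1_0(B)$. The right-hand side vanishes
only if $\phi_l$ is a multiple of $a$. As $\phi_l(1)=0$ and $a(1)>0$, this forces $\phi_l=0$.
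\hfill$\square$

\begin{thebibliography}{99}

\bibitem{Arnold66} V.~I. Arnold.
On an a priori estimate in the theory of hydrodynamical stability.
\emph{Amer. Math. Soc. Transl. Ser. 2}, 79:267--269, 1969.

\bibitem{BS26} S.~Bachmann and S.~Schraven.
Nonlinear adiabatic theorem for the Gross--Pitaevskii equation.
arXiv:2611.02231, 2026.

\bibitem{Berry87} M.~V. Berry.
Quantum phase corrections from adiabatic iteration.
\emph{Proc. Roy. Soc. London Ser. A}, 414:31--46, 1987.

\bibitem{CC98} X.~Cabr\'e and S.~Chanillo.
Stable solutions of semilinear elliptic problems in convex domains.
\emph{Selecta Math. (N.S.)}, 4:1--10, 1998.

\bibitem{CS12} A.~Choffrut and V.~\v{S}ver\'ak.
Local structure of the set of steady-state solutions to the 2D incompressible
Euler equations. \emph{Geom. Funct. Anal.}, 22:136--201, 2012.

\bibitem{CV79} Y.~Colin de Verdi\`ere and J.~Vey.
Le lemme de Morse isochore. \emph{Topology}, 18:283--293, 1979.

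\bibitem{CDG21} P.~Constantin, T.~D. Drivas, and D.~Ginsberg.
Flexibility and rigidity in steady fluid motion.
\emph{Comm. Math. Phys.}, 385:521--563, 2021.

\bibitem{DL89} R.~J. DiPerna and P.-L. Lions.
Ordinary differential equations, transport theory and Sobolev spaces.
\emph{Invent. Math.}, 98:511--547, 1989.

\bibitem{FJ20} C.~Fermanian Kammerer and A.~Joye.
A nonlinear quantum adiabatic approximation.
\emph{Nonlinearity}, 33:4715--4751, 2020.

\bibitem{FL07} F.~Z. Fernandes and M.~C. Lopes Filho.
Two-dimensional incompressible ideal flows in a noncylindrical material domain.
arXiv:math/0702026, 2007.

\bibitem{GG17} Z.~Gang and P.~Grech.
An adiabatic theorem for the Gross--Pitaevskii equation.
arXiv:1508.02351, 2015.

\bibitem{Hamilton82} R.~S. Hamilton.
The inverse function theorem of Nash and Moser.
\emph{Bull. Amer. Math. Soc. (N.S.)}, 7:65--222, 1982.

\bibitem{Hannay85} J.~H. Hannay.
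Angle variable holonomy in adiabatic excursion of an integrable Hamiltonian.
\emph{J. Phys. A}, 18:221--230, 1985.

\bibitem{Hormander76} L.~H\"ormander.
The boundary problems of physical geodesy.
\emph{Arch. Rational Mech. Anal.}, 62:1--52, 1976.

\bibitem{JP93} A.~Joye and C.-E. Pfister.
Superadiabatic evolution and adiabatic transition probability between two
nondegenerate levels isolated in the spectrum.
\emph{J. Math. Phys.}, 34:454--479, 1993.

\bibitem{Kato50} T.~Kato.
On the adiabatic theorem of quantum mechanics.
\emph{J. Phys. Soc. Japan}, 5:435--439, 1950.

\bibitem{Kozono85} H.~Kozono.
On existence and uniqueness of a global classical solution of the
two-dimensional Euler equation in a time-dependent domain.
\emph{J. Differential Equations}, 57:275--302, 1985.

\bibitem{LM75} A.~Leung and K.~Meyer.
Adiabatic invariants for linear Hamiltonian systems.
\emph{J. Differential Equations}, 17:32--43, 1975.

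\bibitem{Moser65} J.~Moser.
On the volume elements on a manifold.
\emph{Trans. Amer. Math. Soc.}, 120:286--294, 1965.

\bibitem{Neishtadt84} A.~I. Neishtadt.
The separation of motions in systems with rapidly rotating phase.
\emph{J. Appl. Math. Mech.}, 48:133--139, 1984.

\bibitem{Nenciu93} G.~Nenciu.
Linear adiabatic theory. Exponential estimates.
\emph{Comm. Math. Phys.}, 152:479--496, 1993.

\bibitem{VW08} J.~Vanneste and D.~Wirosoetisno.
Two-dimensional Euler flows in slowly deforming domains.
\emph{Phys. D}, 237:774--799, 2008.

\bibitem{WV05} D.~Wirosoetisno and J.~Vanneste.
Persistence of steady flows of a two-dimensional perfect fluid in deformed
domains. \emph{Nonlinearity}, 18:2657--2680, 2005.

\end{thebibliography}

\end{document}
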